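\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mL}{\mathcal{L}}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Convexity and domination for Hitchin representations]{Convexity of length functions and domination for Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

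\begin{abstract}
The Hitchin component of a closed surface for $PSL(n,\R)$ contains the one for $PSp(2m,\R)$ if $n=2m$, and the one for $PSO(m,m+1)$ if $n=2m+1$. We prove that the length spectrum of any Hitchin representation outside this locus is uniformly larger than that of some representation inside it. This settles a conjecture of Tholozan, who proved the case $n=3$. The proof joins any two Hitchin representations by a path along which all length functions are convex, by renormalizing the holonomy across the spiralling leaves of a geodesic lamination. As an application, every critical point of the Hilbert entropy lies in the symplectic or orthogonal locus.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a closed oriented surface of genus at least two, with fundamental group $\Gamma$. A representation $\Gamma\to PSL(n,\R)$ is \emph{Fuchsian} if it is the holonomy of a hyperbolic metric followed by the irreducible representation of $PSL(2,\R)$. The \emph{Hitchin component} $\Hit_n$ is the space of conjugacy classes of deformations of Fuchsian representations. For $\rho\in\Hit_n$ and $\gamma\in\Gamma\smallsetminus\{1\}$, the logarithms $\lambda_1>\dots>\lambda_n$ of the moduli of the eigenvalues of $\rho(\gamma)$ define the \emph{length functions} and the \emph{Hilbert length}
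\[
\ell^k_\rho(\gamma)=\lambda_1+\dots+\lambda_k\quad(1\le k\le n-1),\qquad L_\rho(\gamma)=\lambda_1-\lambda_n .
\]
Thus $L_\rho=\ell^1_\rho+\ell^{n-1}_\rho$. We say that $\rho$ \emph{dominates} $\sigma$ if $L_\sigma\le L_\rho$.

When $n=2$, no point of Teichm\"uller space dominates another one \cite{Thu}. When $n=3$, Tholozan \cite{Tho} proved that every non-Fuchsian $\rho$ satisfies $L_\sigma\le\kappa L_\rho$ for some Fuchsian $\sigma$ and some $\kappa<1$. Lee and Zhang \cite{LZ} had conjectured that, for every $n$, each Hitchin representation dominates a Fuchsian one. As reported in \cite{Tho}, Labourie observed that this fails for $n\ge4$. Tholozan then proposed a corrected conjecture: each Hitchin representation should dominate a Hitchin representation into $PSp(2m,\R)$ if $n=2m$, and into $PSO(m,m+1)$ if $n=2m+1$. These are exactly the \emph{self-dual} points of $\Hit_n$, the fixed points of the contragredient involution $\rho\mapsto\rho^*$.

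The proof in \cite{Tho} uses the Blaschke metric of a convex projective structure on $S$, which is special to $n=3$. To the best of our knowledge the conjecture was open for every $n\ge4$. We prove it, with a uniform gain and for all the length functions at once.

\begin{mainthm}\label{A}
If $\rho\in\Hit_n$ is not self-dual, there are a self-dual $\sigma\in\Hit_n$ and a constant $\kappa<1$ such that
\[
\ell^k_\sigma(\gamma)\le\kappa\,\frac{\ell^k_\rho(\gamma)+\ell^{n-k}_\rho(\gamma)}2
\]
for every $\gamma\ne1$ and every $k$. In particular $L_\sigma\le\kappa L_\rho$.
\end{mainthm}

The same $\sigma$ also shortens translation lengths in the symmetric space by the factor $\kappa$ (Remark \ref{norms}). We obtain $\sigma$ as the unique minimum point of a function that is invariant under duality. Its uniqueness comes from the following convexity theorem.

\begin{mainthm}\label{B}
Let $\rho_0,\rho_1\in\Hit_n$.
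\begin{enumerate}
\item There is a real analytic path $(\rho_t)_{t\in[0,1]}$ from $\rho_0$ to $\rho_1$ such that $t\mapsto\ell^k_{\rho_t}(\gamma)$ is convex for every $\gamma\neq1$ and every $k$.
\item If $\rho_0\ne\rho_1$, there are $\sigma\in\Hit_n$ and $\kappa<1$ such that $\ell^k_\sigma\le\frac\kappa2(\ell^k_{\rho_0}+\ell^k_{\rho_1})$ for every $k$.
\end{enumerate}
\end{mainthm}

Finding fixed points by convexity and properness of lengths goes back to Kerckhoff \cite{Ke}. We follow this scheme, which also appears in the work of Rosmondi \cite{Ro}, in a setting that resembles ours. There, leaves spiralling to a closed geodesic are given a finite length by removing a divergent part, provided that their signed masses balance. The resulting function is still proper and strictly convex. Here, a curve crossing a closed leaf of a lamination has an infinite product of matrices as holonomy, and the divergent part is a diagonal matrix. The diagonal parts on the two sides of the leaf must balance, and what is left after removing them is still convex.

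For $n=2$, part (1) of Theorem \ref{B} is the convexity of lengths in shear coordinates, due to Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS} and to Th\'eret \cite{The}. For general $n$, the description of holonomies by totally positive matrices is due to Fock and Goncharov \cite{FG}. Our paths are modelled on the coordinates of Bonahon and Dreyer \cite{BD1,BD2}, although we do not use their parametrization theorems. The step from positivity to convexity is Kingman's \cite{Ki}. Convexity of this kind has also been used by Ishibashi to find fixed points of finite groups on cluster varieties. Domination results in the opposite direction, with the Hitchin or positive representation as the larger one, can be found in \cite{BG,DL}.

Our application concerns critical points. Let $h(\rho)$ be the \emph{Hilbert entropy}, the exponential growth rate in $T$ of the number of conjugacy classes with $L_\rho(\gamma)\le T$. It is maximal exactly on the Fuchsian locus, by Crampon \cite{Cr} for $n=3$ and by Potrie and Sambarino \cite{PS} in general.

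\begin{mainthm}\label{C}
Every critical point of $h\colon\Hit_n\to\R$ is self-dual. In particular, for $n=3$ the critical points are exactly the Fuchsian representations.

Moreover, a finite sum $\sum a_i\ell^{k_i}(\gamma_i)$ with positive coefficients has at most one critical point on $\Hit_n$, and this point is its global minimum. For a sum of Hilbert lengths, this point is self-dual.
\end{mainthm}

Section \ref{S1} collects the facts we need on Hitchin representations, total positivity and spiralling laminations. In Section \ref{S2} we build the path $\rho_t$, first in a triangle and then across the closed leaf, and prove that lengths are convex along it. Section \ref{S3} deals with properness and strict convexity. Theorems \ref{A} and \ref{C} are deduced in Section \ref{S4}.

\section{Hitchin representations and spiralling laminations}\label{S1}

\subsection{Hitchin representations}

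Fix a hyperbolic metric on $S$, so that $\Gamma<PSL(2,\R)$ acts on the upper half-plane $\HH$. Write $|\gamma|$ for the translation length of $\gamma$. Put $G=PGL(n,\R)$; its elements will be represented by matrices of determinant $\pm1$. Let $\tau\colon PSL(2,\R)\to G$ be the action on homogeneous polynomials of degree $n-1$, in the basis $\binom{n-1}{i}^{1/2}X^{n-1-i}Y^i$, $0\le i\le n-1$.

A representation is \emph{Hitchin} if a continuous path joins it to a conjugate of $\tau|_\Gamma$. Hitchin representations form a union of connected components of the real algebraic set $\Hom(\Gamma,G)$, and $\Hit_n$ is their quotient by conjugation in $G$.

\begin{theorem}[Labourie \cite{La}]\label{Lab}
Let $\rho$ be Hitchin. For $\gamma\ne1$, the eigenvalues of $\rho(\gamma)$ are real and have distinct moduli. There is an equivariant map $\xi$ from $\partial\HH$ to the space of complete flags of $\R^n$ that sends the attracting fixed point of each $\gamma\neq 1$ to the attracting flag of $\rho(\gamma)$, and such that
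\[
\xi^{a_1}(x_1)+\xi^{a_2}(x_2)+\xi^{a_3}(x_3)=\R^n
\]
whenever $x_1,x_2,x_3$ are distinct and $a_1+a_2+a_3=n$.
\end{theorem}

The contragredient $\rho^*(\gamma)={}^t\rho(\gamma)^{-1}$ is again Hitchin, and $\ell^k_{\rho^*}=\ell^{n-k}_\rho$. Hitchin \cite{Hi} parametrizes the analytic manifold $\Hit_n$ by holomorphic differentials $(q_2,\dots,q_n)$, and duality acts by $q_i\mapsto(-1)^iq_i$. Its fixed locus, where the odd differentials vanish, is the Hitchin component of $PSp(2m,\R)$ if $n=2m$ and of $PSO(m,m+1)$ if $n=2m+1$.

Every $\gamma$ is conjugate to a word of length $O(|\gamma|)$ in a fixed generating set. So for each $\rho$ there is a constant $C_\rho$ with
\begin{equation}\label{upper}
0<\ell^k_\rho(\gamma)\le C_\rho|\gamma|\qquad\text{for all }\gamma\ne1\text{ and all }k.
\end{equation}

\subsection{Total positivity}

Let $A_{IJ}$ denote the minor of $A$ with rows $I$ and columns $J$. Write $I\le J$ if, for every $r$, the $r$-th smallest element of $I$ is at most that of $J$. Let $\mB$ be the set of upper triangular matrices of determinant $1$ with $A_{IJ}>0$ whenever $I\le J$. All their other minors vanish.

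For $a+b\le n$, let $\Delta_{a,b}(A)$ be the minor formed by the rows $a+1,\dots,a+b$ and the last $b$ columns, with $\Delta_{a,0}=1$. If $A$ is upper triangular, the product of its first $b$ diagonal entries is $d_b(A)=\det A/\Delta_{b,n-b}(A)$. The following result is classical; see \cite{BFZ,FZ}.

\begin{theorem}\label{TP}
An upper triangular matrix of determinant $1$ lies in $\mB$ if and only if all the $\Delta_{a,b}$ are positive. The $\Delta_{a,b}$ with $1\le b\le n-1$ define a bijection from $\mB$ onto a positive orthant. On $\mB$, every minor is a Laurent polynomial in the $\Delta_{a,b}$ with non-negative coefficients.
\end{theorem}

Let $w=\tau\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. It is antidiagonal with alternating entries $\pm1$, and $w^2=1$ in $G$. For $\det A=1$ put $A^\dagger=wA^{-1}w^{-1}$. Jacobi's formula for the minors of the inverse gives
\begin{equation}\label{dagger}
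A^\dagger_{IJ}=A_{J'I'},\qquad\text{where } I'=\{1,\dots,n\}\smallsetminus\{n+1-i\,|\,i\in I\}.
\end{equation}
So $A$ and $A^\dagger$ have the same minors, and the transpose of $A^\dagger$ lies in $\mB$ when $A$ does.

Let $F$ be the standard flag of $\R^n$. In the next lemma indices are taken modulo $3$.

\begin{lemma}\label{triple}
Let $g_1,g_2,g_3\in G$ be such that each $A_i=g_i^{-1}g_{i+1}w$ is upper triangular, and let $a_1+a_2+a_3=n$. Then
\begin{equation}\label{cyc}
\left|\frac{\Delta_{a_1,a_2}(A_1)}{d_{a_3}(A_3)}\right|
=\left|\frac{\Delta_{a_2,a_3}(A_2)}{d_{a_1}(A_1)}\right|
=\left|\frac{\Delta_{a_3,a_1}(A_3)}{d_{a_2}(A_2)}\right| ,
\end{equation}
and this number is non-zero if and only if the subspaces $g_iF^{a_i}$ span $\R^n$.
\end{lemma}

\begin{proof}
Form a square matrix from the first $a_i$ columns of $g_i$, for $i=1,2,3$. We compute the modulus of its determinant after multiplying on the left by $g_1^{-1}$. The first block becomes the first $a_1$ basis vectors. Since $g_1^{-1}g_2=\pm A_1w$, the second block consists, up to signs and order, of the last $a_2$ columns of $A_1$. Since $g_1^{-1}g_3=\pm wA_3^{-1}$, the exterior product of the third block is $\pm d_{a_3}(A_3)^{-1}$ times that of the last $a_3$ basis vectors. This gives the first expression in \eqref{cyc}. Multiplying by $g_2^{-1}$ or $g_3^{-1}$ gives the other two.
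\end{proof}

Triples $A_1,A_2,A_3$ of this form are exactly the triples of upper triangular elements of $G$ satisfying
\begin{equation}\label{rel}
A_1wA_2wA_3w=1 .
\end{equation}

\subsection{Spiralling laminations}\label{spiral}

Let $c$ be an oriented simple closed geodesic of $S$. Spinning an ideal triangulation of $S\smallsetminus c$ around $c$ gives a geodesic lamination $\mL$ whose complementary regions are ideal triangles. It consists of $c$ and of finitely many isolated leaves, each spiralling to $c$ at both ends. We spin so that, on both sides, these ends are asymptotic to $c$ in its positive direction.

Let $\mE$ be the set of oriented lifts to $\HH$ of the isolated leaves. A leaf $e\in\mE$ goes from $e^-$ to $e^+$, and $\bar e$ is the same leaf reversed. No non-trivial element of $\Gamma$ sends $e$ to $e$ or to $\bar e$. Write $e\prec f$ if the half-plane on the right of $f$ is strictly contained in the half-plane on the right of $e$. Thus an oriented geodesic meets the leaves that it crosses from left to right in increasing order.

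The endpoints of the leaves in $\mE$ form a single orbit $\Omega$, the set of forward endpoints of the lifts of $c$. For $x\in\Omega$, let $\gamma_x$ be the generator of the stabilizer of $x$ that has $x$ as attracting point. The \emph{fan} of $x$ is $\mE_x=\{e\in\mE\,|\,e^+=x\}$.

Choose coordinates in which $x=\infty$ and $\gamma_x(z)=rz$, with $r>1$. The fan is then a family of vertical lines, ordered by $\prec$ from left to right, which accumulates only at the axis of $\gamma_x$. The axis divides it into a \emph{left} and a \emph{right half-fan}. Consecutive leaves of a half-fan are two sides of a triangle. We have $e\prec\gamma_x^{-1}e$ in the left half-fan and $e\prec\gamma_xe$ in the right one.

\begin{lemma}\label{chain}
If $e\prec f$, there is a finite chain $e=e_0\prec\dots\prec e_m=f$ such that, for each $i$, either $e_i^+=e_{i+1}^+$ or $e_i^-=e_{i+1}^-$.
\end{lemma}

\begin{proof}
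A geodesic segment from $e$ to $f$ crosses finitely many lifts of $c$. Near each of them it meets only leaves of the corresponding fan, which share an endpoint. Elsewhere it meets finitely many leaves, and consecutive ones are sides of a triangle.
\end{proof}

\subsection{Framings}

\begin{definition}
A \emph{framing} of a Hitchin representation $\rho$ is a map $g\colon\mE\to G$ with the following properties, where $M(e,f)=g(e)^{-1}g(f)$.
\begin{enumerate}
\item $g(\gamma e)=\rho(\gamma)g(e)$, $g(\bar e)=g(e)w$ and $g(e)F=\xi(e^+)$.
\item If $e^+=f^+$, the upper triangular element $M(e,f)$ is represented by a matrix with positive diagonal. This matrix lies in $\mB$ if $e\prec f$ are consecutive leaves of a half-fan.
\end{enumerate}
\end{definition}

Note that $M(\gamma e,\gamma f)=M(e,f)$, and that $g(e)wF=\xi(e^-)$. Let $e_1,e_2,e_3$ be the sides of a triangle, oriented and numbered clockwise. Then $e_i\prec\bar e_{i+1}$ are consecutive in the fan of $e_i^+$. The three \emph{corner matrices}
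\[
A_i=M(e_i,\bar e_{i+1})=g(e_i)^{-1}g(e_{i+1})w
\]
lie in $\mB$ and satisfy \eqref{rel}.

\begin{proposition}
Every Hitchin representation has a framing.
\end{proposition}

\begin{proof}
For $\tau|_\Gamma$, choose equivariantly elements $u(e)\in PSL(2,\R)$ sending $(0,\infty)$ to $(e^-,e^+)$, with $u(\bar e)=u(e)\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. If $e\prec f$ lie in a fan, then $u(e)^{-1}u(f)$ is upper triangular with three positive entries. Its image under $\tau$ is a Pascal matrix multiplied on both sides by positive diagonal matrices, so it lies in $\mB$. Hence $\tau\circ u$ is a framing.

Now follow a path of Hitchin representations starting from $\tau|_\Gamma$. The flags $\xi(x)$, for $x\in\Omega$, are attracting flags, so they move continuously. They stay pairwise transverse by Theorem \ref{Lab}. Since $g\mapsto(gF,gwF)$ is a fibration over the space of transverse pairs, we can continue $g$ along the path on one leaf from each orbit, and extend it by (1). The diagonal entries in (2) never vanish. By Theorem \ref{Lab} and Lemma \ref{triple}, neither do the minors $\Delta_{a,b}$ of the corner matrices. All these numbers therefore stay positive, and (2) follows from Theorem \ref{TP}. Finally, framings are carried along by conjugation.
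\end{proof}

\section{Paths of representations}\label{S2}

In this section we fix Hitchin representations $\rho_0,\rho_1$, with framings $g_0,g_1$ and associated maps $M_0,M_1$. We interpolate between $M_0$ and $M_1$ in each triangle (Subsection \ref{intri}) and across each lift of $c$ (Subsection \ref{across}). We then check that the result defines a representation (Subsection \ref{path}) whose lengths are convex in the parameter (Subsection \ref{convex}).

\subsection{Interpolation in a triangle}\label{intri}

A continuous function on $[0,1]$ will be called \emph{log-convex} if it is identically zero, or positive with convex logarithm. A function $t\mapsto ae^{st}$ with $a>0$ is \emph{log-affine} of \emph{slope} $s$. A family of matrices $(A_t)$ is \emph{log-convex} if all its minors are.

\begin{lemma}\label{lc}
\begin{enumerate}
\item Finite sums, finite products and continuous pointwise limits of log-convex functions are log-convex. Log-convex families of matrices of determinant $1$ are stable under products, continuous pointwise limits and $\dagger$.
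\item Suppose that a finite sum of products of log-convex functions is log-affine of slope $s$. Then in every non-zero summand all the factors are log-affine, and their slopes add up to $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Log-convexity amounts to the inequalities $f((1-\theta)t+\theta t')\le f(t)^{1-\theta}f(t')^\theta$. These pass to products and limits, and to sums by H\"older's inequality. For matrices, use the Cauchy--Binet formula and \eqref{dagger}.

For (2), multiply by $e^{-st}$, so that the sum is constant. The summands are convex, hence affine. A positive affine function with convex logarithm is constant. So in a non-zero summand the logarithms of the factors are convex with affine sum, and each of them is affine.
\end{proof}

Given $A^0,A^1\in\mB$, their \emph{interpolation} is the family $A^t\in\mB$ with
\[
\Delta_{a,b}(A^t)=\Delta_{a,b}(A^0)^{1-t}\Delta_{a,b}(A^1)^t .
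\]
By Theorem \ref{TP} it is well defined, analytic and log-convex. Its diagonal entries are log-affine.

\begin{lemma}\label{tri}
If two triples $(A^0_i)$ and $(A^1_i)$ in $\mB^3$ satisfy \eqref{rel}, so does the triple of interpolations $(A^t_i)$.
\end{lemma}

\begin{proof}
Let $\epsilon=\pm1$ be such that $A^0_1wA^0_2wA^0_3w=\epsilon\,\mathrm{id}$. We look for upper triangular matrices $B_2^t,B_3^t$ with
\[
(wB^t_2w)\,B^t_3=\epsilon\,(wA^t_1)^{-1},
\]
and such that $B_3^t$ has the same diagonal as $A_3^t$. This is a Gauss decomposition, because $wB^t_2w$ is lower triangular. The leading principal minors of the right-hand side are the numbers $\pm\Delta_{0,b}(A_1^t)\neq0$. So the solution exists, is unique and is continuous in $t$.

The triple $(A_1^t,B_2^t,B_3^t)$ satisfies \eqref{rel}. By the first equality in \eqref{cyc}, the functions $|\Delta_{a,b}(B^t_2)|$ are log-affine, and hence so are the $|d_b(B_2^t)|$. By the second equality, so are the $|\Delta_{a,b}(B^t_3)|$. Uniqueness gives $B_i^0=A_i^0$, so by continuity all these minors are positive. It also gives $B^1_i=\pm A^1_i$, and the sign is $+$ by positivity. Therefore $B_i^t=A_i^t$ for $i=2,3$.
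\end{proof}

For consecutive leaves $e\prec f$ of a half-fan, let $M_t(e,f)$ be the interpolation of $M_0(e,f)$ and $M_1(e,f)$. Extend $M_t$ to all pairs of leaves of a half-fan by the cocycle rule $M_t(e,f)M_t(f,h)=M_t(e,h)$.

\subsection{Crossing the closed leaf}\label{across}

Fix $x\in\Omega$. For $e,f\in\mE_x$ and $s=0,1$, let $D_s(e,f)$ be the diagonal part of $M_s(e,f)$, and put
\[
D_t(e,f)=D_0(e,f)^{1-t}D_1(e,f)^t .
\]
This is a cocycle on the whole fan. If $e$ and $f$ lie in the same half-fan, it is the diagonal part of $M_t(e,f)$.

Put $P_t(e)=M_t(e,\gamma_xe)$. For $s=0,1$ we have $P_s(e)=g_s(e)^{-1}\rho_s(\gamma_x)g_s(e)$, and $g_s(e)F$ is the attracting flag of $\rho_s(\gamma_x)$. So the diagonal part $\Lambda_s$ of $P_s(e)$ lists the moduli of the eigenvalues of $\rho_s(\gamma_x)$ in decreasing order. It follows that the diagonal part of $P_t(e)$ is
\[
\Lambda_t=\Lambda_0^{1-t}\Lambda_1^t
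\]
for every $e$ in \emph{either} half-fan. This is the balance between the two sides of $c$.

The entries of $\Lambda_t$ are strictly decreasing. Hence there is a unique unipotent upper triangular matrix $N_t(e)$, analytic in $t$, with
\[
P_t(e)=N_t(e)\Lambda_tN_t(e)^{-1}.
\]
If $e$ and $f$ lie in the same half-fan, the invariance of $M_t$ under $\gamma_x$ gives $M_t(e,f)P_t(f)=P_t(e)M_t(e,f)$. So $N_t(e)^{-1}M_t(e,f)N_t(f)$ commutes with $\Lambda_t$ and is diagonal. In other words,
\begin{equation}\label{NDN}
M_t(e,f)=N_t(e)\,D_t(e,f)\,N_t(f)^{-1}.
\end{equation}
For $t=0,1$ the same argument applies to all $e,f\in\mE_x$. For other values of $t$, we take \eqref{NDN} as the definition of $M_t(e,f)$ when $e$ and $f$ lie in different half-fans. In this way $M_t$ is a cocycle on every fan. It is $\Gamma$-invariant, since no choice has been made.

\begin{lemma}\label{fan}
If $e\prec f$ lie in $\mE_x$, then $M_t(e,f)$ is a log-convex family in $\mB$.
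\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, $\mB$ is stable under multiplication by upper triangular matrices of determinant $1$ with non-negative minors. So if $e$ and $f$ lie in the same half-fan, the claim follows from Lemma \ref{lc}.

Otherwise $e$ is in the left half-fan and $f$ is in the right one. For any unipotent upper triangular $U$ we have $\Lambda_t^{-m}U\Lambda_t^m\to\mathrm{id}$ as $m\to\infty$. Therefore
\begin{align*}
N_t(e)&=\lim_{m\to\infty}P_t(e)^{-m}\Lambda_t^m=\lim_{m\to\infty}M_t(e,\gamma_x^{-m}e)\,\Lambda_t^m,\\
N_t(f)^{-1}&=\lim_{m\to\infty}\Lambda_t^{-m}P_t(f)^m=\lim_{m\to\infty}\Lambda_t^{-m}M_t(f,\gamma_x^mf).
\end{align*}
Here $e\prec\gamma_x^{-m}e$ and $f\prec\gamma_x^mf$, and each of these pairs lies in a half-fan. The diagonal matrices $\Lambda_t^{\pm m}$ and $D_t(e,f)$ have log-affine entries. So the three factors in \eqref{NDN} are log-convex, and so is their product.

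Finally, let $e'$ be the leaf following $e$. Then $M_t(e,f)=M_t(e,e')M_t(e',f)$ lies in $\mB$, because the first factor does and the second has non-negative minors.
\end{proof}

\subsection{The path $\rho_t$}\label{path}

\begin{proposition}\label{frames}
For every $t\in[0,1]$ there is a map $g_t\colon\mE\to G$, unique up to left multiplication by an element of $G$, such that $g_t(\bar e)=g_t(e)w$ for all $e$, and $g_t(e)^{-1}g_t(f)=M_t(e,f)$ whenever $e^+=f^+$.
\end{proposition}

\begin{proof}
On the six oriented sides of a triangle, the conditions determine $g_t$ from any one of its values. They are consistent by Lemma \ref{tri}. Now let $Y$ be a component of the complement in $\HH$ of the lifts of $c$. The triangles in $Y$ are the vertices of a trivalent tree, whose edges are the leaves in $Y$. So $g_t$ can be defined on these leaves, uniquely up to left multiplication. It then satisfies the required condition on every half-fan contained in $Y$.

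The components $Y$ are in turn the vertices of a tree, whose edges are the lifts of $c$. The two halves of $\mE_x$ lie in the two components adjacent to the axis of $\gamma_x$. Since $M_t$ is a cocycle on $\mE_x$, the condition holds for all pairs of leaves in different halves as soon as it holds for one such pair. This fixes the constant on one component in terms of the constant on the other. Propagating along the tree gives existence and uniqueness.
\end{proof}

Normalize by $g_t(e_*)=1$ for a fixed leaf $e_*$. For $\gamma\in\Gamma$, the map $e\mapsto g_t(\gamma e)$ satisfies the same conditions as $g_t$. Hence
\[
g_t(\gamma e)=\rho_t(\gamma)g_t(e)
\]
for a representation $\rho_t\colon\Gamma\to G$. By uniqueness, at $t=0,1$ we recover the given representations and framings, up to conjugation. By Lemma \ref{chain}, each $\rho_t(\gamma)=g_t(\gamma e_*)$ is a finite product of copies of $w$ and of matrices \eqref{NDN}, so it is analytic in $t$. In particular every $\rho_t$ is Hitchin. We call $(\rho_t)$ the \emph{path associated with $c$}.

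\subsection{Convexity of lengths}\label{convex}

Put $M_t(e,f)=g_t(e)^{-1}g_t(f)$ for all $e,f\in\mE$. Then $M_t(\bar f,\bar e)=M_t(e,f)^\dagger$.

\begin{proposition}\label{pos}
If $e\prec f$, then $M_t(e,f)$ is represented by a log-convex family of matrices of determinant $1$. If moreover $e$ and $f$ have no common endpoint, all the minors of these matrices are positive.
\end{proposition}

\begin{proof}
Factor $M_t(e,f)$ along a chain given by Lemma \ref{chain}. By Lemma \ref{fan}, a step with $e_i^+=e_{i+1}^+$ gives a log-convex family $A_t\in\mB$. A step with $e_i^-=e_{i+1}^-$ gives a family $A_t^\dagger$, with $A_t$ of the same kind. The first claim follows from Lemma \ref{lc}.

If $e$ and $f$ have no common endpoint, both kinds of step occur, so two adjacent factors are of different kinds. For $A,B\in\mB$, all $k\times k$ minors of $AB^\dagger$ and of $B^\dagger A$ are positive. Indeed, in the Cauchy--Binet formula the term with intermediate set $\{n-k+1,\dots,n\}$, respectively $\{1,\dots,k\}$, is positive. The other factors have non-negative minors and positive principal minors, so they preserve this property.
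\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\,(1)]
We use the path associated with $c$. If the axis of $\gamma$ is a lift of $c$, then $\rho_t(\gamma)$ is conjugate to a power of $\Lambda_t$, and $\ell^k_{\rho_t}(\gamma)$ is affine in $t$.

Otherwise the axis crosses some $e\in\mE$ from left to right. Then $e\prec\gamma^me$ for $m\geq1$, and $M_t(e,\gamma^me)=g_t(e)^{-1}\rho_t(\gamma)^mg_t(e)$. Let $\Sigma_k(A)$ be the sum of all the $k\times k$ minors of $A$. When these are non-negative, it is a norm of the $k$-th exterior power of $A$. The spectral radius formula gives
\begin{equation}\label{gelfand}
\ell^k_{\rho_t}(\gamma)=\lim_{m\to\infty}\frac1m\log\Sigma_k\big(M_t(e,\gamma^me)\big).
\end{equation}
By Proposition \ref{pos}, this is a limit of convex functions of $t$.
\end{proof}

\section{Properties of the length functions}\label{S3}

\subsection{Properness}

The following fact is standard. We include the argument in the form that we need.

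\begin{proposition}\label{proper}
Let $(\sigma_j)$ be Hitchin representations with $\ell^1_{\sigma_j}(\gamma)\le C|\gamma|$ for all $j$ and all $\gamma\neq1$. After conjugating and passing to a subsequence, $\sigma_j$ converges to a Hitchin representation.
\end{proposition}

\begin{proof}
Fix a finite symmetric generating set of $\Gamma$. There is a constant $C'$, independent of $j$, such that every product of $m$ generators has spectral radius at most $e^{C'm}$ under $\sigma_j$. By the theorem of Berger and Wang \cite{BW}, the joint spectral radius of the images of the generators is then at most $e^{C'}$. So there is a norm on $\R^n$ in which they all have operator norm at most $2e^{C'}$ \cite{RS}. By John's theorem, this norm is within a factor $\sqrt n$ of a Euclidean one. After conjugation, the generators therefore have images in a fixed compact subset of $G$. Any limit is Hitchin, since Hitchin representations form a closed set.
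\end{proof}

\subsection{Strict convexity}

Lengths cannot all be strictly convex along the path associated with $c$, because the length of $c$ is affine. We show that there is a gain whenever a curve crosses $c$ three times, and then combine two curves that fill $S$.

\begin{proposition}\label{strict}
Suppose that $\rho_0$ and $\rho_1$ are not conjugate. If $e\prec f$ are separated by three lifts of $c$, then no minor of $M_t(e,f)$ of size $1\le k\le n-1$ is log-affine.
\end{proposition}

\begin{proof}
Let $x$ be the forward endpoint of the middle lift, and use the coordinates of Subsection \ref{spiral}. Distinct lifts of $c$ have no common endpoint, so the endpoints of the middle lift are not endpoints of $e$ or $f$. Hence, for $\delta$ small, the leaves in
\[
\mJ=\{h\in\mE_x\,:\,|h^-|<\delta\}
\]
separate $e$ from $f$ and share no endpoint with them. By \eqref{dagger} we may replace $(e,f)$ with $(\bar f,\bar e)$, so we can assume that $e\prec h\prec f$ for all $h\in\mJ$. Suppose that $M_t(e,f)_{IJ}$ is log-affine, with $|I|=|J|=k$. We will show that $\rho_0$ and $\rho_1$ are conjugate.

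\smallskip
\emph{Step 1: slopes.} For $h\in\mJ$ we have
\[
M_t(e,f)_{IJ}=\sum_KM_t(e,h)_{IK}\,M_t(h,f)_{KJ},
\]
and all the factors are positive by Proposition \ref{pos}. By Lemma \ref{lc}, every $M_t(e,h)_{IK}$ is log-affine. Let $q_h(K)$ be its slope. For $h\prec h'$ in $\mJ$, apply Lemma \ref{lc} to
\[
M_t(e,h')_{IK'}=\sum_KM_t(e,h)_{IK}\,M_t(h,h')_{KK'}.
\]
We find that
\begin{equation}\label{slopes}
M_1(h,h')_{KK'}=e^{-q_h(K)}\,M_0(h,h')_{KK'}\,e^{q_{h'}(K')}
\end{equation}
for all $K,K'$ of size $k$.

\smallskip
\emph{Step 2: the slopes are additive.} We claim that $q=q_h$ has the form $q(K)=\sum_{i\in K}q_i$. This is automatic if $k=1$ or $k=n-1$, so let $2\le k\le n-2$. The minors $p_K=M_t(e,h)_{IK}$ satisfy the Pl\"ucker relations
\[
p_{Hi_1i_3}\,p_{Hi_2i_4}=p_{Hi_1i_2}\,p_{Hi_3i_4}+p_{Hi_1i_4}\,p_{Hi_2i_3},
\]
where $|H|=k-2$ and $i_1<i_2<i_3<i_4$ lie outside $H$. By Lemma \ref{lc} the three products have the same slope. It follows that, for $|H|=k-1$ and $i,j\notin H$, the difference $q(Hi)-q(Hj)$ is unchanged when one element of $H$ is exchanged. So it is a number $q_{ij}$ that does not depend on $H$.

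Choosing $H$ disjoint from $\{i,j,l\}$ gives $q_{ij}+q_{jl}=q_{il}$. Hence $q_{ij}=q_i-q_j$ for some $q_1,\dots,q_n$. Then $q(K)-\sum_{i\in K}q_i$ is constant, and the constant can be absorbed in the $q_i$. This proves the claim.

Let $Q_h=\diag(e^{q_1},\dots,e^{q_n})$, seen in $G$. A matrix is determined up to a scalar by its $k$-th exterior power. So \eqref{slopes} becomes
\begin{equation}\label{gauge}
M_1(h,h')=Q_h^{-1}M_0(h,h')\,Q_{h'}
\end{equation}
in $G$, for all $h,h'\in\mJ$.

\smallskip
\emph{Step 3: invariance.} If $A\in\mB$ and $DAD'=A$ in $G$, with $D$ and $D'$ diagonal, then $D=D'=1$. This is because the first row and the last column of $A$ have no zero entry. Now $\gamma_x^{-1}\mJ\subset\mJ$, and $M_0,M_1$ are $\Gamma$-invariant. Comparing \eqref{gauge} for a pair $h\prec h'$ and for its image under $\gamma_x^{-1}$, we get $Q_{\gamma_x^{-1}h}=Q_h$.

Every finite subset of $\mE_x$ is sent into $\mJ$ by a power of $\gamma_x$. Moreover $\Gamma$ acts transitively on $\Omega$, and the stabilizer of $x$ is generated by $\gamma_x$. So $Q$ extends to a $\Gamma$-invariant map on $\mE$, and \eqref{gauge} holds whenever $h$ and $h'$ lie in the same fan.

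\smallskip
\emph{Step 4: conjugation.} By \eqref{gauge}, for $y\in\Omega$ the element
\[
a_y=g_1(h)\,Q_h^{-1}g_0(h)^{-1}
\]
does not depend on $h\in\mE_y$. It satisfies $a_{\gamma y}=\rho_1(\gamma)a_y\rho_0(\gamma)^{-1}$. Since $Q_h$ fixes $F$ and $wF$, the element $a_y$ sends $\xi_0(z)$ to $\xi_1(z)$ whenever $z$ equals $y$ or is joined to $y$ by a leaf of $\mE$.

If $y$ and $y'$ are joined by such a leaf, then $a_y^{-1}a_{y'}$ fixes the flags $\xi_0$ at the three vertices of a triangle. Two of these flags force it to be diagonal in some basis. By Theorem \ref{Lab}, the line of the third flag has no zero coordinate in this basis. Hence $a_y=a_{y'}$. By Lemma \ref{chain}, any two points of $\Omega$ are connected by finitely many leaves. So $a_y$ does not depend on $y$, and it conjugates $\rho_0$ to $\rho_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}\,(2)]
Choose simple closed geodesics $c_1,c_2$ that cut $S$ into disks. Let $\mL_i$ be a lamination spiralling to $c_i$ as in Subsection \ref{spiral}, and let $\sigma_i$ be the midpoint of the path from $\rho_0$ to $\rho_1$ associated with $c_i$. Call \emph{$i$-block} a pair $e\prec f$ of lifted leaves of $\mL_i$ that are separated by three lifts of $c_i$.

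The lifts of $c_1$ and $c_2$ cut $\HH$ into polygons of bounded diameter, so every geodesic ray crosses infinitely many of these lifts. Hence, for some $i$, it crosses both leaves of an $i$-block transversely, in order and at positive times. This is an open condition on the initial vector. The unit tangent bundle of $S$ is compact, so there are $R>0$ and finitely many blocks with the following property: every open oriented geodesic segment of length $R$ crosses a $\Gamma$-translate of one of them.

By Propositions \ref{pos} and \ref{strict}, there is $\varepsilon>0$ such that each of these blocks satisfies
\begin{equation}\label{gain}
M_{1/2}(e,f)_{IJ}\le e^{-\varepsilon}\sqrt{M_0(e,f)_{IJ}\,M_1(e,f)_{IJ}}
\end{equation}
for all minors of size $1,\dots,n-1$.

Fix $\gamma\neq1$, an index $k$ and a point $o$ on the axis of $\gamma$. The segment from $o$ to $\gamma^mo$ contains $\lfloor m|\gamma|/R\rfloor$ disjoint open subsegments of length $R$. In each of them choose a translate of one of our blocks, and let $r_i(m)$ be the number of $i$-blocks chosen. We claim that
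\begin{equation}\label{defect}
\frac{\ell^k_{\rho_0}(\gamma)+\ell^k_{\rho_1}(\gamma)}2-\ell^k_{\sigma_i}(\gamma)\ \ge\ \varepsilon\limsup_{m\to\infty}\frac{r_i(m)}m .
\end{equation}
If the axis is a lift of $c_i$, both sides vanish. Otherwise, take a lifted isolated leaf $e$ of $\mL_i$ that the axis crosses from left to right, between $\gamma^{-1}o$ and $o$. Factor $M_t(e,\gamma^{m+1}e)$ at the leaves of the chosen $i$-blocks. The Cauchy--Binet formula writes $\Sigma_k(M_t(e,\gamma^{m+1}e))$ as a sum of products $u(t)$ of log-convex minors. By \eqref{gain}, each product satisfies
\[
u(1/2)\le e^{-\varepsilon r_i(m)}\sqrt{u(0)u(1)}.
\]
By the Cauchy--Schwarz inequality, their sum satisfies the same bound. Now \eqref{gelfand} gives \eqref{defect}.

Let $\sigma$ be the midpoint of a path from $\sigma_1$ to $\sigma_2$ given by part (1). Since $r_1(m)+r_2(m)=\lfloor m|\gamma|/R\rfloor$, averaging \eqref{defect} over $i=1,2$ yields
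\[
\ell^k_\sigma(\gamma)\le\frac{\ell^k_{\sigma_1}(\gamma)+\ell^k_{\sigma_2}(\gamma)}2\le\frac{\ell^k_{\rho_0}(\gamma)+\ell^k_{\rho_1}(\gamma)}2-\frac{\varepsilon}{2R}|\gamma| .
\]
By \eqref{upper}, the statement holds with $\kappa=1-\varepsilon/\big(R(C_{\rho_0}+C_{\rho_1})\big)$.
\end{proof}

\section{Domination}\label{S4}

\subsection{The self-dual representation}

\begin{proof}[Proof of Theorem \ref{A}]
Put $\bar\ell^{\,k}=\frac12(\ell^k_\rho+\ell^{n-k}_\rho)$, and define $K\colon\Hit_n\to(0,\infty]$ by
\[
K(\sigma)=\sup_{k,\ \gamma\ne1}\frac{\ell^k_\sigma(\gamma)}{\bar\ell^{\,k}(\gamma)} .
\]
Since $\rho\ne\rho^*$ in $\Hit_n$, Theorem \ref{B}\,(2) applied to $\rho$ and $\rho^*$ shows that $\inf K<1$. By \eqref{upper} and Proposition \ref{proper}, a minimizing sequence has a convergent subsequence. The function $K$ is a supremum of continuous functions, so it is lower semicontinuous. Hence it attains its infimum at some $\sigma$.

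This minimum point is unique. Indeed, Theorem \ref{B}\,(2) applied to two distinct minimum points would give a point where $K$ is strictly smaller. On the other hand $\bar\ell^{\,k}=\bar\ell^{\,n-k}$, so $K(\sigma^*)=K(\sigma)$. Therefore $\sigma^*=\sigma$, and the theorem holds with $\kappa=K(\sigma)$. The inequality for Hilbert lengths is the sum of the cases $k=1$ and $k=n-1$.
\end{proof}

The representation $\sigma$ just found is canonical, so the map $\rho\mapsto\sigma$ commutes with the action of the mapping class group.

\begin{remark}\label{norms}
Let $\lambda_\rho(\gamma)=(\lambda_1,\dots,\lambda_n)$. Theorem \ref{A} says that $\lambda_\sigma(\gamma)$ is majorized by $\frac\kappa2(\lambda_\rho(\gamma)+\lambda_{\rho^*}(\gamma))$. Equivalently, it lies in the convex hull of the permutations of this vector. Since $\lambda_{\rho^*}(\gamma)$ is a permutation of $-\lambda_\rho(\gamma)$, we get
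\[
\|\lambda_\sigma(\gamma)\|\le\kappa\,\|\lambda_\rho(\gamma)\|
\]
for every norm on $\R^n$ that is invariant under permutations. The Euclidean norm gives the translation length in the Riemannian symmetric space of $G$.
\end{remark}

\subsection{Critical points}

\begin{proof}[Proof of Theorem \ref{C}]
The entropy $h$ is positive, finite and real analytic on $\Hit_n$; see \cite{BCLS,PS}. Suppose that $\rho$ is not self-dual. Take $\sigma$ and $\kappa$ from Theorem \ref{A}, and a path from $\rho_0=\rho$ to $\rho_1=\sigma$ from Theorem \ref{B}\,(1). Convexity gives $L_{\rho_t}\le(1-(1-\kappa)t)L_\rho$, and so
\[
h(\rho_t)\ge\frac{h(\rho)}{1-(1-\kappa)t}.
\]
The derivative of $h(\rho_t)$ at $t=0$ is thus at least $(1-\kappa)h(\rho)>0$, and $\rho$ is not critical. When $n=3$ the self-dual representations are the Fuchsian ones, and they are critical because they maximize $h$ \cite{Cr}.

Now let $\Phi=\sum a_i\ell^{k_i}(\gamma_i)$ with $a_i>0$, and let $\rho_0$ be a critical point of $\Phi$. Join it to any $\rho_1$ by a path from Theorem \ref{B}\,(1). Then $\Phi(\rho_t)$ is convex with zero derivative at $t=0$, so $\Phi(\rho_1)\ge\Phi(\rho_0)$. Thus $\rho_0$ is a global minimum point, and by Theorem \ref{B}\,(2) there is no other one. If $\Phi$ is a sum of Hilbert lengths, it is invariant under duality, and hence $\rho_0^*=\rho_0$.
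\end{proof}

\end{document}
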